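\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Perron's method at a fixed scale and an algebraic rate\\
for elementary strategies in zero-sum differential games}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study zero-sum stochastic differential games over the elementary feed-back strategies of S\^{\i}rbu. Both players may control the diffusion coefficient, which may be degenerate, and no convexity is assumed. For data that are Lipschitz in space and $1/2$-H\"older in time, we show that the upper and the lower value can be guaranteed within $Ch^{\gamma}$ by Markov strategies on any time grid of mesh $h$, where $\gamma=1/(2d^2+12d+24)$ and $d$ is the dimension of the state. Under the Isaacs condition these strategies form an approximate saddle point. Under S\^{\i}rbu's weaker assumptions, the mesh needed for a given accuracy is bounded explicitly through the moduli of the data. The proof combines a Perron construction at a fixed scale with a new form of the Crandall--Ishii theorem on sums, in which the test functions touch on balls of polynomial size. We also obtain an algebraic error estimate for monotone schemes for degenerate Isaacs equations in every dimension.
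\end{abstract}

\section{Introduction}
The values of zero-sum stochastic differential games were identified with viscosity solutions of the Isaacs equations by Fleming and Souganidis \cite{fs}, in a model where a strategy is played against an open-loop control. S\^{\i}rbu \cite{s1} considered a symmetric model. Each player observes only the state and changes actions at finitely many stopping rules. Using the Stochastic Perron Method, he proved that the upper and lower values over these \emph{elementary strategies} are the unique viscosity solutions of the two Isaacs equations, that they satisfy the Dynamic Programming Principle (DPP), and that $\eps$-saddle points exist under the Isaacs condition. In \cite{s2} he showed that Markov strategies on a sufficiently fine deterministic grid are already $\eps$-optimal, as in the deterministic theory of \cite{ks}. Path-dependent games have been studied in \cite{pz}, \cite{ptz} and \cite{tz}.

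The results of \cite{s1} and \cite{s2} do not say how often a player has to act in order to come within $\eps$ of the value. With a single player, a grid of mesh $h$ costs at most $Ch^{1/6}$ by Krylov \cite{k1}, and $Ch^{1/4}$ by Jakobsen, Picarelli and Reisinger \cite{jpr}. These estimates, like those for numerical schemes in \cite{bj}, are obtained by mollifying semi-solutions, which requires a convex Hamiltonian. For non-convex equations, monotone approximations converge by \cite{bs}. Rates are known for first order equations \cite{so}, in one space dimension \cite{j1}, for obstacle problems \cite{j2}, for non-local equations of order less than two \cite{bcj}, and for uniformly elliptic or parabolic equations. The last case is due to Caffarelli and Souganidis \cite{cs1}, Krylov \cite{k2} and Turanova \cite{t}, and depends on regularity theory. For general degenerate second order Isaacs equations, finding a rate is a well known open problem (see the introduction of \cite{bcj}), and we are not aware of any earlier solution.

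This paper has two goals:
\begin{enumerate}
\item to prove a quantitative form of the main theorem of \cite{s1}, under the same assumptions. For Lipschitz data it gives an algebraic rate, so that a number of actions polynomial in $1/\eps$ is enough for $\eps$-optimality (Theorem \ref{main}),
\item to prove a theorem on sums which keeps track of the size of the balls where the test functions touch (Proposition \ref{sums}). This takes the place of convexity and of ellipticity, and also yields a rate for monotone schemes (Corollary \ref{schemes}).
\end{enumerate}
The exponent we obtain is explicit and depends only on the dimension. We do not claim that it is sharp.

The plan of the proof is that of \cite{s1} and \cite{s2}, which build on Ishii \cite{i}: define semi-solutions that compare to the value by It\^o's Lemma, take envelopes, and close the gap by comparison. Our semi-solutions are touched at every point by a quadratic polynomial on a ball of fixed radius $\delta$. Their envelopes satisfy the opposite inequality for test functions that touch on balls of radius $2\delta$. This last property is essentially the $\delta$-viscosity property of Caffarelli and Souganidis \cite{cs1}, \cite{cs2}.

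The new step is the comparison. The usual theorem on sums \cite[Theorem 3.2]{cil} relies on Alexandrov's theorem, which gives no bound on the radius of touching. We separate the variables one coordinate at a time instead. Suppose a sum $f_1+f_2$ of semi-convex functions has a maximum, and consider $f_1(x+se)+f_2(x-se)$ for a unit vector $e$. By the argument of Jensen \cite{je}, for each small $s$ the contact set in $x$ has a definite measure. Hence two well separated values of $s$ share a contact point. D'Alembert's identity for the wave equation then produces a maximum in $s$ between them, and there the two functions are decoupled in the direction $e$.

\section{The Game and the Strategies}
\subsection{The State Equation}
We keep the framework of \cite{s1}. The actions belong to compact metric spaces $U$ and $V$, and the state follows
\begin{equation}\label{sde}
dX_t=b(t,X_t,u_t,v_t)\,dt+\sigma(t,X_t,u_t,v_t)\,dW_t,\qquad X_s=x\in\R^d,\quad s\le t\le T.
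\end{equation}
Here $W$ is a $d'$-dimensional Brownian motion on a fixed probability space, with respect to a filtration $\mathbb F^s$ satisfying the usual conditions. The first player receives $\E[g(X_T)]$ from the second.

The \emph{standing assumptions} are as follows. The functions $b,\sigma,g$ are continuous, $g$ is bounded (we normalize $|g|\le1$), and for all $t,u,v$
\begin{align*}
{\bf (L)}\quad&|b(t,x,u,v)-b(t,y,u,v)|+|\sigma(t,x,u,v)-\sigma(t,y,u,v)|\le L(R)|x-y|,\quad |x|,|y|\le R,\\
{\bf (LG)}\quad&|b(t,x,u,v)|+|\sigma(t,x,u,v)|\le C_0(1+|x|),\quad x\in\R^d.
\end{align*}
We measure the regularity in time by
$$\omega_R(h)\triangleq\sqrt h+\sup\frac{|b(t,x,u,v)-b(t',x,u,v)|+|\sigma(t,x,u,v)-\sigma(t',x,u,v)|}{1+|x|},$$
where the supremum is over $|t-t'|\le h$, $|x|\le R$ and all $u,v$. The function $\omega_R$ is continuous and increases strictly from $0$ to $\infty$. For algebraic rates, and only there, we add the hypothesis
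$${\bf (H)}\quad g\text{ is Lipschitz, and for some }L\text{ we have }L(R)\le L\text{ and }\omega_R(h)\le L\sqrt h\text{ for all }R,h.$$

Let $S\triangleq[0,T]\times\R^d$, with points $z=(t,x)$. For smooth $\varphi$ put
$$\A^{u,v}\varphi\triangleq\varphi_t+b(\cdot,u,v)\cdot\varphi_x+\tfrac12Tr\big(\sigma\sigma^T(\cdot,u,v)\varphi_{xx}\big),$$
$$\HH^+\varphi\triangleq\min_{v\in V}\max_{u\in U}\A^{u,v}\varphi,\qquad \HH^-\varphi\triangleq\max_{u\in U}\min_{v\in V}\A^{u,v}\varphi.$$
The upper and lower Isaacs equations are $-\HH^{\pm}w=0$ on $[0,T)\times\R^d$ with $w(T,\cdot)=g$. The Isaacs condition is $\HH^+=\HH^-$.

All balls $B_r(z)$ are closed and Euclidean, and $B_r\triangleq B_r(0)$. We write $|\sigma|$ for the Frobenius norm and $\|A\|$ for the operator norm. The symbols $D$ and $D^2$ denote the gradient and the Hessian in all variables. A function $P$ \emph{touches $f$ from above at $z$ with radius $\delta$} if $P(z)=f(z)$ and $f\le P$ on the part of $B_\delta(z)$ where $f$ is defined. Touching from below is defined in the same way. Unless stated otherwise, $c$ and $C$ are positive constants that depend only on $d,T,C_0$, and on the constants in {\bf (H)} when it is assumed.

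\subsection{Elementary Strategies and Sampled Feed-backs}
Let $(\mathcal B^s_t)_{s\le t\le T}$ be the raw filtration of the path space $C([s,T],\R^d)$. Its stopping times with values in $[s,T]$ are called stopping rules.

\begin{Definition}[Elementary Strategies, \cite{s1}]
The set $\mathcal U(s,s)$ consists of the maps
$$u(t,y)=\sum_{j=1}^n\xi_j(y)1_{\{\tau_{j-1}(y)<t\le\tau_j(y)\}},$$
where $s=\tau_0\le\dots\le\tau_n=T$ are stopping rules and each $\xi_j$ is $U$-valued and $\mathcal B^s_{\tau_{j-1}}$-measurable. The set $\mathcal V(s,s)$ is defined likewise, with values in $V$.
\end{Definition}

By \cite[Proposition 2.4]{s1}, for each pair of elementary strategies equation \eqref{sde} has a unique strong solution $X=X^{s,x;u,v}$. By {\bf (LG)}, it satisfies $\E\sup_t|X_t|^2\le C(1+|x|^2)$. The lower and upper values are
$$V^-(s,x)\triangleq\sup_{u\in\mathcal U(s,s)}\inf_{v\in\mathcal V(s,s)}\E[g(X^{s,x;u,v}_T)]\le\inf_{v\in\mathcal V(s,s)}\sup_{u\in\mathcal U(s,s)}\E[g(X^{s,x;u,v}_T)]\triangleq V^+(s,x).$$
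The strategies we construct are simple Markov strategies and counter-strategies in the sense of \cite{s2}.

\begin{Definition}[Sampled Feed-backs]
A feed-back for the second player is a Borel map $\hat v:S\to V$. A counter feed-back for the first player is a Borel map $\hat u:S\times V\to U$. Let $\pi=\{s=t_0<\dots<t_N=T\}$ be a grid, with mesh $|\pi|\triangleq\max_k(t_{k+1}-t_k)$. For $v\in\mathcal V(s,s)$ and $t_k<t\le t_{k+1}$ we set
$$\hat v_\pi(t,y)\triangleq\hat v(t_k,y(t_k)),\qquad \hat u_\pi[v](t,y)\triangleq\hat u\big(t_k,y(t_k),v(t,y)\big).$$
The same terms are used with the players exchanged.
\end{Definition}

Clearly $\hat v_\pi\in\mathcal V(s,s)$. We also have $\hat u_\pi[v]\in\mathcal U(s,s)$. To see this, let $v$ be given by $(\xi_j,\tau_j)$, and order the stopping rules $\tau_{k,j}=(\tau_j\vee t_k)\wedge t_{k+1}$ lexicographically. On $(\tau_{k,j-1},\tau_{k,j}]$ play $\hat u(t_k,y(t_k),\xi_j(y))$ if $\tau_{j-1}\le\tau_{k,j-1}$. Otherwise the interval is empty, and we assign to it a fixed action. This choice is $\mathcal B^s_{\tau_{k,j-1}}$-measurable.

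\section{Perron's Method at a Fixed Scale}
We work with the upper equation. The lower one is reduced to it by exchanging the players and changing the sign of $g$. Denote by $\mathcal P_\delta(z)$ the set of polynomials $P$ in $(t,x)$, of degree at most two, such that $|DP(z)|\le1/\delta$ and $\|D^2P\|\le1/\delta$.

\begin{Definition}[Semi-Solutions at Scale $\delta$]\label{def:semi}
Let $0<\delta\le1$. A bounded function $w:S\to\R$ is a super-solution of upper Isaacs at scale $\delta$, written $w\in\mathcal U^+_\delta$, if
\begin{enumerate}
\item $w(T,\cdot)\ge g$,
\item for each $z\in S$, some $P\in\mathcal P_\delta(z)$ with $\HH^+P(z)\le0$ touches $w$ from above at $z$ with radius $\delta$.
\end{enumerate}
The set $\mathcal U^-_\delta$ of sub-solutions at scale $\delta$ is defined by reversing the two inequalities and touching from below.
\end{Definition}

These functions are continuous, since $|w(z')-w(z)|\le2|z'-z|/\delta$ when $|z'-z|\le\delta$. If $w\in\mathcal U^+_\delta$ and $P$ is its polynomial at $z$, then for every $m\ge2$
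\begin{equation}\label{global}
w(z')\le P(z')+2(1+\|w\|_\infty)\Big(\frac{|z'-z|}{\delta}\Big)^m\qquad\text{for all }z'\in S.
\end{equation}
Indeed, $P(z')\ge-\|w\|_\infty-\frac32|z'-z|^2/\delta^2$ outside $B_\delta(z)$. The constants $\pm1$ belong to $\mathcal U^\pm_\delta$, so we can define
$$v^-_\delta\triangleq\sup_{w\in\mathcal U^-_\delta}w,\qquad v^+_\delta\triangleq\inf_{w\in\mathcal U^+_\delta}w.$$

\begin{Theorem}[Perron at scale $\delta$]\label{perron}
Under the standing assumptions:
\begin{enumerate}
\item $v^\pm_\delta\in\mathcal U^\pm_\delta$ and $-1\le v^-_\delta\le V^+\le v^+_\delta\le1$.
\item Let $z_0\in[0,T)\times\R^d$ and $P\in\mathcal P_{2\delta}(z_0)$. If $P$ touches $v^+_\delta$ from above at $z_0$ with radius $2\delta$, then $\HH^+P(z_0)\ge0$. If $P$ touches $v^-_\delta$ from below at $z_0$ with radius $2\delta$, then $\HH^+P(z_0)\le0$.
\end{enumerate}
\end{Theorem}

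The proof needs a Lemma, which turns semi-solutions into strategies.

\begin{Lemma}\label{verif}
For each $w\in\mathcal U^+_\delta$ there is a feed-back $\hat v$ with the following property. Let $(s,x)\in S$, let $\pi$ be a grid on $[s,T]$ of mesh $h\le1$, and let $X=X^{s,x;u,\hat v_\pi}$ with $u\in\mathcal U(s,s)$. Then, for all $\mathbb F^s$-stopping times $s\le\rho\le T$ and all $R\ge1$, $m\ge2$,
$$\E[w(\rho,X_\rho)]\le w(s,x)+C(m)(1+\|w\|_\infty)\,\mathcal E,$$
where $C(m)$ depends only on $m,d,T,C_0$, and
\begin{equation}\label{err}
\mathcal E\triangleq\frac{1+|x|^2}{R^2}+\frac{R^2(1+L(R))\,\omega_R(h)}{\delta}+\frac{R^2}{\delta^2}\Big(\frac{R\sqrt h}{\delta}\Big)^{m-2}.
\end{equation}
Similarly, for each $w\in\mathcal U^-_\delta$ there is a counter feed-back $\hat u$ such that
$$\E[w(\rho,X_\rho)]\ge w(s,x)-C(m)(1+\|w\|_\infty)\,\mathcal E$$
for $X=X^{s,x;\hat u_\pi[v],v}$ and all $v\in\mathcal V(s,s)$.
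\end{Lemma}

\noindent Proof: we use the Kuratowski--Ryll-Nardzewski selection theorem in the following form. A closed subset of a product of two $\sigma$-compact Polish spaces, with non-empty sections over the first factor, contains the graph of a Borel map.

Let $w\in\mathcal U^+_\delta$. Consider the triples $(z,P,v)$ where $P$ is as in Definition \ref{def:semi} and $\max_u\A^{u,v}P(z)\le0$. They form a closed set, by continuity of $w,b,\sigma$. So there are Borel maps $z\mapsto(P^z,\hat v(z))$ with
$$\A^{u,\hat v(z)}P^z(z)\le0\quad\text{for all }u\in U.$$
For $w\in\mathcal U^-_\delta$ we select $P^z$ in the same way. We also select a maximizer of $u\mapsto\A^{u,v}P(z)$ which is Borel in $(z,P,v)$. Composing the two gives $\hat u$ with $\A^{\hat u(z,v),v}P^z(z)\ge0$ for all $v\in V$. From here on the two cases differ only by signs, and we treat the first.

We may assume $|x|<R$, since otherwise $\mathcal E\ge1$. Let $\rho'=\rho\wedge\inf\{t:|X_t|\ge R\}$ and $Z_t=(t\wedge\rho',X_{t\wedge\rho'})$. Then $\mathbb P(\rho'<\rho)\le C(1+|x|^2)/R^2$, so replacing $\rho$ by $\rho'$ accounts for the first term of $\mathcal E$. Before $\rho'$ the coefficients are bounded by $2C_0R$. Hence
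\begin{equation}\label{mom}
\E|Z_t-Z_{t_k}|^p\le C(p)R^p(t-t_k)^{p/2},\qquad t_k\le t\le t_{k+1},\quad p\ge1.
\end{equation}
Fix $k$ and let $P=P^{Z_{t_k}}$. Its coefficients are bounded and known at time $t_k$. Writing $u_t,v_t$ for the actions played, It\^o's Lemma gives
$$\E[P(Z_{t_{k+1}})-w(Z_{t_k})]=\E\int_{t_k}^{t_{k+1}}1_{\{t<\rho'\}}\A^{u_t,v_t}P(Z_t)\,dt.$$
On $\{t<\rho'\}$ we have $\A^{u_t,v_t}P(Z_{t_k})\le0$ by the choice of the feed-back. Since $P\in\mathcal P_\delta(Z_{t_k})$, we also have
$$|\A^{u_t,v_t}P(Z_t)-\A^{u_t,v_t}P(Z_{t_k})|\le\frac{CR}{\delta}\Big((1+L(R))|Z_t-Z_{t_k}|+R\,\omega_R(h)\Big).$$
Together with \eqref{global}, \eqref{mom} and $\sqrt h\le\omega_R(h)$, this yields
$$\E[w(Z_{t_{k+1}})-w(Z_{t_k})]\le C(m)(1+\|w\|_\infty)(t_{k+1}-t_k)\Big(\frac{R^2(1+L(R))\omega_R(h)}{\delta}+\frac{R^mh^{m/2-1}}{\delta^m}\Big).$$
Summing over $k$ completes the proof. $\diamond$

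\medskip
\noindent Proof of Theorem \ref{perron}:

\noindent{\bf 1.} Use Lemma \ref{verif} with $\rho=T$ and $m=4$. Let $h\to0$ and then $R\to\infty$. This shows that $w\ge V^+$ for $w\in\mathcal U^+_\delta$ and $w\le V^+$ for $w\in\mathcal U^-_\delta$, which proves the inequalities.

Now fix $z$ and take $w_n\in\mathcal U^+_\delta$ with $w_n(z)\to v^+_\delta(z)$. Their polynomials $P_n$ at $z$ have bounded coefficients, so a subsequence converges to some $P\in\mathcal P_\delta(z)$ with $\HH^+P(z)\le0$. Since $v^+_\delta\le w_n\le P_n$ on $B_\delta(z)\cap S$, the limit touches $v^+_\delta$ from above at $z$ with radius $\delta$. Thus $v^+_\delta\in\mathcal U^+_\delta$. The proof for $v^-_\delta$ is the same.

\noindent{\bf 2.} Suppose that $P$ touches $v^+_\delta$ as in the statement and $\HH^+P(z_0)<0$. Put $\tilde P(z)=P(z)+\eta(|z-z_0|^2-\eta^2)$. Choose $0<\eta<\delta$ so small that $B_\eta(z_0)$ does not meet $\{t=T\}$ and
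$$\tilde P\in\mathcal P_\delta(z),\quad \HH^+\tilde P(z)<0\qquad\text{for all }z\in B_\eta(z_0)\cap S.$$
Define $w=v^+_\delta\wedge\tilde P$ on $B_{2\delta}(z_0)\cap S$ and $w=v^+_\delta$ elsewhere. Then $w\le v^+_\delta$, with equality outside $B_\eta(z_0)$. At a point where $w=v^+_\delta$, the polynomial of $v^+_\delta$ also serves for $w$. At any other point $z$ we have $w(z)=\tilde P(z)$ and $B_\delta(z)\subset B_{2\delta}(z_0)$, so $\tilde P$ serves. Hence $w\in\mathcal U^+_\delta$, although $w(z_0)<v^+_\delta(z_0)$. This is a contradiction. For $v^-_\delta$, use $v^-_\delta\vee\big(P-\eta(|z-z_0|^2-\eta^2)\big)$. $\diamond$

\section{Verification by Comparison and Rate of Convergence}
To each accuracy $\eps\in(0,1]$ we attach a scale $r(\eps)$, computed from the moduli of the data. Let $R\triangleq4/\sqrt\eps$, and let $K_0$ be the smallest number such that
\begin{equation}\label{K0}
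K_0\ge2/\eps,\qquad |g(x)-g(y)|\le\eps+K_0|x-y|^2\quad\text{for }|x|,|y|\le R.
\end{equation}
Put
$$\lambda\triangleq\mu(1+L(R)^2),\qquad K\triangleq K_0e^{\lambda T},\qquad r(\eps)\triangleq\omega_R^{-1}(1/K).$$
Here $\mu\ge1$ depends only on $d$ and $C_0$, and is fixed in the proof of Lemma \ref{comp}. The definitions give
\begin{equation}\label{sizes}
1/K\le\eps,\qquad R^2\le8K,\qquad L(R)^2\le\lambda\le C\sqrt K,\qquad r(\eps)\le K^{-2}.
\end{equation}
Under {\bf (H)} we have $K\le C/\eps$, and therefore $r(\eps)\ge c\,\eps^2$. Finally, let
$$\nu\triangleq\frac{(d+2)(d+4)}2,\qquad\gamma\triangleq\frac1{4\nu+8}=\frac1{2d^2+12d+24}.$$

\begin{Theorem}\label{main}
Under the standing assumptions, there are constants $c,C$ such that:
\begin{enumerate}
\item If $\eps\in(0,1]$ and $0<\delta\le c\,r(\eps)^\nu$, then
$$v^-_\delta\le V^+\le v^+_\delta\le v^-_\delta+C\eps(1+|x|^2)\quad\text{on }S.$$
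In particular, $V^+$ is continuous.
\item For each $\eps\in(0,1]$ there are a feed-back $\hat v$ and a counter feed-back $\hat u$ such that
\begin{equation}\label{dpp}
\begin{aligned}
\E\big[V^+(\rho,X_\rho^{s,x;u,\hat v_\pi})\big]&\le V^+(s,x)+C\eps(1+|x|^2),\\
\E\big[V^+(\rho,X_\rho^{s,x;\hat u_\pi[v],v})\big]&\ge V^+(s,x)-C\eps(1+|x|^2)
\end{aligned}
\end{equation}
for all $(s,x)\in S$, $u\in\mathcal U(s,s)$, $v\in\mathcal V(s,s)$, all stopping times $s\le\rho\le T$, and all grids with $\omega_R(|\pi|)\le r(\eps)^{\nu+2}$.
\item Assume {\bf (H)}. For each $h>0$ there are $\hat v$ and $\hat u$ such that \eqref{dpp} holds with $h^\gamma$ in place of $\eps$, for all grids with $|\pi|\le h$. In particular,
$$0\le\sup_{u\in\mathcal U(s,s)}\E\big[g(X_T^{s,x;u,\hat v_\pi})\big]-V^+(s,x)\le C(1+|x|^2)\,h^\gamma.$$
\end{enumerate}
The corresponding statements hold for $V^-$, with the players exchanged. If the Isaacs condition holds, then $V^-=V^+$. If {\bf (H)} holds as well, then for each $h>0$ the players have feed-backs $u^*:S\to U$ and $v^*:S\to V$ such that
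$$\E\big[g(X_T^{s,x;u,v^*_\pi})\big]-C(1+|x|^2)h^\gamma\le V^\pm(s,x)\le\E\big[g(X_T^{s,x;u^*_\pi,v})\big]+C(1+|x|^2)h^\gamma$$
for all $(s,x)$, all elementary $u,v$ and all grids with $|\pi|\le h$.
\end{Theorem}

\begin{Remark}\label{rem}
The Theorem contains \cite[Theorem 4.1]{s1}. The DPP follows by letting $\eps\to0$ in \eqref{dpp}, and $\rho=T$ gives approximate saddle points under the Isaacs condition. A smooth function touching $v^+_\delta$ from below also touches its polynomial from below, so $v^+_\delta$ is a viscosity super-solution. Likewise $v^-_\delta$ is a sub-solution, and the common locally uniform limit $V^+$ is a solution. For uniqueness, use {\bf (LG)} to choose $\mu'>0$ such that
\begin{equation}\label{psi}
\psi(t,x)\triangleq e^{\mu'(T-t)}(1+|x|^2)\quad\text{satisfies}\quad\A^{u,v}\psi\le-1\ \text{ for all }u,v.
\end{equation}
If $w$ is a bounded USC sub-solution with $w(T,\cdot)\le g$, then $w-v^+_\delta-\eta\psi$ has no positive maximum for any $\eta>0$. At such a maximum $P+\eta\psi$ would be a test function with $\HH^+(P+\eta\psi)<0$. Hence $w\le V^+$, and super-solutions are treated symmetrically.
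\end{Remark}

\noindent Proof of Theorem \ref{main}: item 1 combines Theorem \ref{perron} with the comparison result, Lemma \ref{comp}, which is proved below.

For item 2, write $r=r(\eps)$ and take $\delta=c\,r^\nu$. Apply Lemma \ref{verif} to $v^+_\delta$ and $v^-_\delta$, with $R=4/\sqrt\eps$ and $m=2\nu+3$. The first term of \eqref{err} is at most $\eps(1+|x|^2)$. By \eqref{sizes}, the second is at most $CK^2r^2\le C\eps$. Since $R\sqrt{|\pi|}/\delta\le CRr^2\le Cr$, the third is at most $CKr^{-2\nu}r^{2\nu+1}\le C\eps$. Therefore, for $X=X^{s,x;u,\hat v_\pi}$,
$$\E[V^+(\rho,X_\rho)]\le\E[v^+_\delta(\rho,X_\rho)]\le v^+_\delta(s,x)+C\eps(1+|x|^2)\le V^+(s,x)+C\eps(1+|x|^2).$$
The other inequality follows in the same way from $v^-_\delta$.

Under {\bf (H)}, the condition on the grid holds as soon as $\sqrt h\le c\,\eps^{2\nu+4}$. We can thus take $\eps=Ch^\gamma$. If this number exceeds $1$, item 3 is trivial because $|V^+|\le1$. Its last assertion is the case $\rho=T$.

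Under the Isaacs condition, the semi-solutions at scale $\delta$ of the two equations coincide. Both values then lie between $v^-_\delta$ and $v^+_\delta$, so they are equal by item 1. We take $v^*$ from item 3 for $V^+$, and $u^*$ from item 3 for $V^-$. $\diamond$

\subsection{A Theorem on Sums with a Radius}
This subsection does not involve the game. A function $f:\R^n\to\R$ is \emph{$a$-semi-convex} if $f+\frac a2|\cdot|^2$ is convex. At each $x$ it then has a sub-gradient, meaning a vector $p$ with $f(x+h)\ge f(x)+p\cdot h-\frac a2|h|^2$ for all $h$. We first record a standard fact.

\begin{Lemma}\label{semi}
Let $f$ be $a$-semi-convex and let $a'\ge0$, $\varrho>0$. Assume that $f(x_0+h)\le f(x_0)+p\cdot h+\frac{a'}2|h|^2$ for $|h|\le2\varrho$. Then $f$ is differentiable at $x_0$ and $p$ is its only sub-gradient there. Every sub-gradient $p'$ at a point $x\in B_\varrho(x_0)$ satisfies $|p'-p|\le(a+2a')|x-x_0|$.
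\end{Lemma}

\noindent Proof: the first claim follows by comparing the upper bound with the sub-gradient inequality at $x_0$. For the second, normalize $x_0=0$, $f(0)=0$, $p=0$, and assume $x\ne0$, $p'\ne0$. With $h=|x|p'/|p'|$,
$$|p'||x|\le f(x+h)-f(x)+\tfrac a2|x|^2\le2a'|x|^2+a|x|^2.\quad\diamond$$

We apply it to sums as follows.
\begin{itemize}
\item[$(*)$] Let $f_1,f_2$ be $1$-semi-convex and $\theta'\ge0$. Suppose $f_1(x_1+h)+f_2(x_2+h)-\theta'|h|^2-q\cdot h$ attains its maximum over $h\in B_{2\varrho}$ at $0$. Then Lemma \ref{semi} applies to each $f_i$ at $x_i$ with $a=1$ and $a'=1+2\theta'$, and $Df_1(x_1)+Df_2(x_2)=q$.
\end{itemize}
Indeed, the sub-gradient inequality for either function gives the upper bound for the other.

The next Lemma is the main step of the paper. Let $\kappa_n\triangleq n(n+6)/2$, so that $\nu=\kappa_d+4$.

\begin{Lemma}[Separation of variables]\label{core}
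For each integer $n\ge0$ there is a constant $\Lambda_n\ge1$ with the following property. Let $N,r>0$ and $\theta\in(0,1]$. Let $f_1,f_2:\R^n\to\R$ be $N$-semi-convex, with
$$f_1(0)=f_2(0)=0,\qquad f_1+f_2\le0\ \text{ on }B_r.$$
Then there are points $y_1,y_2\in B_r$ and symmetric matrices $A_1,A_2$ with
$$\|A_i\|\le\Lambda_nN,\qquad A_1+A_2\le\Lambda_nN\theta I,$$
such that a quadratic polynomial with Hessian $A_i$ touches $f_i$ from above at $y_i$ with radius $r\theta^{\kappa_n}/\Lambda_n$, for $i=1,2$.
\end{Lemma}

\noindent Proof: we use induction on $n$. For $n=0$ there is nothing to prove. Let $n\ge1$. By rescaling the variable and the functions we may take $N=1$ and $r=8$. By $(*)$ we have $Df_1(0)=-Df_2(0)$, and after adding opposite linear functions we may assume that both gradients vanish. Lemma \ref{semi} then shows that $f_1$ and $f_2$ are $12$-Lipschitz on $B_4$.

Let $e$ be the first coordinate vector, and define
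$$G(x,s)\triangleq f_1(x+se)+f_2(x-se)-\theta(|x|^2+s^2),\qquad x\in\R^n,\ s\in\R.$$
This function is $4$-semi-convex. It satisfies d'Alembert's identity
\begin{equation}\label{wave}
G(x,s+\Delta)+G(x,s-\Delta)=G(x+\Delta e,s)+G(x-\Delta e,s),
\end{equation}
as one sees by writing out both sides.

\medskip
\noindent{\bf 1. (Two shifts share a contact point)}
Let $\eta=\theta/51$. Suppose $|s|\le\eta$, $|q|\le\eta$, and
\begin{equation}\label{contact}
x\ \text{ maximizes }\ x'\mapsto G(x',s)-q\cdot x'\ \text{ over }B_3.
\end{equation}
The Lipschitz bound gives $f_1(x+se)+f_2(x-se)\le24\eta$ and $f_1(se)+f_2(-se)\ge-24\eta$. Comparing $x$ with $0$, we find $\theta|x|^2\le48\eta+3\eta=\theta$. So $|x|\le1$.

Let $E\subset B_1\times[-\eta,\eta]$ be the compact set of pairs $(x,s)$ for which \eqref{contact} holds with some $q\in B_\eta$. Let $E_s=\{x:(x,s)\in E\}$. Apply Lemma \ref{semi} to $G(\cdot,s)$ with $a=4$, $a'=0$, $\varrho=1$. It shows that $q=D_xG(x,s)$ in \eqref{contact}, and that $|q-q'|\le4|x-x'|$ for $x,x'\in E_s$ with $|x-x'|\le1$. For $|x-x'|>1$ the same bound is trivial. Thus $x\mapsto q$ is a $4$-Lipschitz map of $E_s$ onto $B_\eta$, and the Lebesgue measure of $E_s$ satisfies
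$$|E_s|\ge(\eta/4)^n|B_1|\qquad\text{for all }|s|\le\eta.$$
This is Jensen's estimate (see \cite{je} and \cite[Lemma A.3]{cil}).

By Fubini's theorem, there is $x_*\in B_1$ such that the compact set $\{s:(x_*,s)\in E\}$ has measure at least $2\eta(\eta/4)^n$. Write its extreme points as $s_\pm=\bar s\pm\Delta$. Then
\begin{equation}\label{Delta}
\eta(\eta/4)^n\le\Delta\le\eta.
\end{equation}
By $(*)$, the slopes in \eqref{contact} at $(x_*,s_\pm)$ are
$$q_\pm=Df_1(x_*+s_\pm e)+Df_2(x_*-s_\pm e)-2\theta x_*.$$
Lemma \ref{semi} with $a=1$, $a'=3$, $\varrho=1$ gives $|q_+-q_-|\le2\cdot7\cdot2\Delta$. So the vector $k\triangleq(q_+-q_-)/(2\Delta)$ satisfies $|k|\le14$.

\medskip
\noindent{\bf 2. (A maximum with respect to the shift)}
Let $q(s)$ and $\ell(s)$ be the affine functions with $q(s_\pm)=q_\pm$ and $\ell(s_\pm)=G(x_*,s_\pm)$. Put
$$\Psi(x,s)\triangleq G(x,s)-\ell(s)-q(s)\cdot(x-x_*)\qquad\text{on }B_3\times[s_-,s_+].$$
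By \eqref{contact}, $\Psi(\cdot,s_\pm)\le0$. For fixed $x$, the function $\Psi(x,s)+2(s-\bar s)^2$ is convex in $s$. Hence
\begin{equation}\label{upper}
\Psi(x,s)\le2\big(\Delta^2-(s-\bar s)^2\big).
\end{equation}
On the other hand, \eqref{wave} gives
$$\Psi(x_*+\Delta e,\bar s)+\Psi(x_*-\Delta e,\bar s)=G(x_*,s_+)+G(x_*,s_-)-2\ell(\bar s)=0.$$
Therefore the maximum of $\Psi(x,s)-\theta(s-\bar s)^2$ over $B_3\times[s_-,s_+]$ is non-negative. Let it be attained at $(\hat x,\hat s)$. By \eqref{upper}, $(2+\theta)(\hat s-\bar s)^2\le2\Delta^2$, which implies
$$|\hat s-\bar s|\le\Delta-\varrho,\qquad\text{where }\varrho\triangleq\theta\Delta/6.$$
Moreover, $(\hat x,\hat s)$ satisfies \eqref{contact} with $q=q(\hat s)\in B_\eta$. So $|\hat x|\le1$, and each $f_i$ is differentiable at $\hat x_i$, where $\hat x_1=\hat x+\hat se$ and $\hat x_2=\hat x-\hat se$. Comparing $(\hat x,\hat s)$ with $(\hat x+h,\hat s+\beta)$ for $|h|\le2$ and $|\beta|\le\varrho$, we obtain
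\begin{equation}\label{joint}
\begin{aligned}
&f_1(\hat x_1+h+\beta e)+f_2(\hat x_2+h-\beta e)\\
&\qquad\le f_1(\hat x_1)+f_2(\hat x_2)+l(h,\beta)+\beta\,k\cdot h+\theta|h|^2+2\theta\beta^2
\end{aligned}
\end{equation}
with $l$ linear. Since equality holds at the origin, $l$ is the differential of the left-hand side there.

\medskip
\noindent{\bf 3. (The first coordinate is separated)}
Write points of $\R^n$ as $(\alpha,y)\in\R\times\R^{n-1}$, and write $k=(k_1,k')$. For $|\alpha_1|,|\alpha_2|,|y|\le\varrho$, choose in \eqref{joint}
$$h=\Big(\frac{\alpha_1+\alpha_2}2,\,y\Big),\qquad\beta=\frac{\alpha_1-\alpha_2}2.$$
Then $h+\beta e=(\alpha_1,y)$, $h-\beta e=(\alpha_2,y)$ and $|h|^2+2\beta^2\le\alpha_1^2+\alpha_2^2+|y|^2$. The mixed term splits:
$$\beta\,k\cdot h=Q(\alpha_1,y)-Q(\alpha_2,y),\qquad Q(\alpha,y)\triangleq\tfrac14k_1\alpha^2+\tfrac12\alpha\,k'\cdot y.$$
Define, on all of $\R^n$,
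$$F_i(\alpha,y)\triangleq f_i(\hat x_i+(\alpha,y))-f_i(\hat x_i)-Df_i(\hat x_i)\cdot(\alpha,y)+(-1)^iQ(\alpha,y)-\theta(\alpha^2+|y|^2).$$
Then \eqref{joint} implies
\begin{equation}\label{sep}
F_1(\alpha_1,y)+F_2(\alpha_2,y)\le0\qquad\text{for }|\alpha_1|,|\alpha_2|,|y|\le\varrho.
\end{equation}
The function $Q$ is affine in $y$ and vanishes for $\alpha=0$. So each $F_i(\alpha,\cdot)$ is $3$-semi-convex, and $F_i(0,y)\ge-\frac32|y|^2$. By \eqref{sep}, it follows that $F_i(\alpha,y)\le\frac32|y|^2$ for $|\alpha|,|y|\le\varrho$.

\medskip
\noindent{\bf 4. (Induction)}
The functions
$$\tilde f_i(y)\triangleq\max_{|\alpha|\le\varrho}\big[F_i(\alpha,y)-\theta\alpha^2\big]$$
are $3$-semi-convex on $\R^{n-1}$ and vanish at $0$. Their sum is non-positive on $B_\varrho$. Apply the induction hypothesis with $N=3$, the same $\theta$, and the radius $\tilde r=\varrho\sqrt\theta/4$. We get points $\tilde y_i\in B_{\tilde r}$ and quadratic polynomials $\tilde P_i$, with Hessians $\tilde A_i$, which touch $\tilde f_i$ from above at $\tilde y_i$ with radius
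$$\tilde\delta=\tilde r\,\theta^{\kappa_{n-1}}/\Lambda_{n-1}\le\varrho/4.$$
Let $\tilde\alpha_i$ attain the maximum defining $\tilde f_i(\tilde y_i)$. The two bounds at the end of part 3 give $\theta\tilde\alpha_i^2\le3|\tilde y_i|^2$, so $|\tilde\alpha_i|\le\varrho/2$. Consequently $\theta\alpha^2+\tilde P_i(y)$ touches $F_i$ from above at $(\tilde\alpha_i,\tilde y_i)$ with radius $\tilde\delta$.

This means that $f_i$ is touched from above at $y_i=\hat x_i+(\tilde\alpha_i,\tilde y_i)\in B_8$, with radius $\tilde\delta$, by a quadratic polynomial with Hessian
$$A_i=-(-1)^iD^2Q+\begin{pmatrix}4\theta&0\\0&\tilde A_i+2\theta I\end{pmatrix}.$$
The terms $D^2Q$ cancel in the sum, so $A_1+A_2\le(3\Lambda_{n-1}+8)\theta I$. Also $\|A_i\|\le3\Lambda_{n-1}+18$. Finally, by \eqref{Delta}, there is $c_n>0$ depending only on $n$ such that
$$\tilde\delta\ge c_n\,\theta^{(n+1)+1+\frac12+\kappa_{n-1}}=c_n\,\theta^{\kappa_n}.\quad\diamond$$

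We pass to semi-continuous functions by sup-convolution, as in the Appendix of \cite{cil}.

\begin{Proposition}[Theorem on sums with a radius]\label{sums}
There is $C$, depending only on $d$, with the following property. Let $\Gamma_1,\Gamma_2\subset\R\times\R^d$ be compact sets containing $0$, and let $N>0$. Let $f_i:\Gamma_i\to\R$ be USC, with $f_i(0)=0$ and
$$f_1(h,\xi)+f_2(h',\xi')\le N|\xi-\xi'|^2\quad\text{on }\Gamma_1\times\Gamma_2.$$
Then, for all $r>0$ and $\theta\in(0,1]$, there are $\zeta_i\in\Gamma_i$, $a_i\in\R$, $p_i\in\R^d$ and symmetric matrices $M_i$ such that
\begin{enumerate}
\item $|\zeta_i|\le Cr$, $\ |a_i|+|p_i|\le CNr$ and $\|M_i\|\le CN$,
\item the polynomial given by $\Pi_i(\zeta_i+(h,\xi))=f_i(\zeta_i)+a_ih+p_i\cdot\xi+\frac12M_i\xi\cdot\xi+Nh^2$ touches $f_i$ from above at $\zeta_i$ with radius $r\theta^{\kappa_d}/C$,
\item $M_1\xi\cdot\xi+M_2\xi'\cdot\xi'\le CN\big(|\xi-\xi'|^2+\theta|\xi|^2\big)$ for all $\xi,\xi'\in\R^d$.
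\end{enumerate}
\end{Proposition}

\noindent Proof: dividing by $N$, we assume $N=1$. The functions
$$\hat f_i(y)\triangleq\max_{(h,\xi)\in\Gamma_i}\big[f_i(h,\xi)-h^2-4|\xi-y|^2\big],\qquad y\in\R^d,$$
are $8$-semi-convex and satisfy $\hat f_i(y)\ge-4|y|^2$. Since $|\xi-\xi'|^2\le2|\xi-y|^2+2|\xi'-y|^2$, their sum is non-positive. In particular $\hat f_i(0)=0$. Lemma \ref{core} provides points $y_i\in B_r$ and matrices $A_i$, with radius of touching $\delta'=r\theta^{\kappa_d}/\Lambda_d$.

Let $\zeta_i=(h_i,\xi_i)$ attain the maximum defining $\hat f_i(y_i)$. As $f_i(h,\xi)\le|\xi|^2$,
$$h_i^2+4|\xi_i-y_i|^2\le|\xi_i|^2+4|y_i|^2\le2|\xi_i-y_i|^2+6r^2.$$
This gives the bounds on $\zeta_i$, on $a_i\triangleq2h_i$ and on $p_i\triangleq8(\xi_i-y_i)$. The function $y\mapsto f_i(\zeta_i)-h_i^2-4|\xi_i-y|^2$ touches $\hat f_i$ from below at $y_i$. So the polynomial touching from above has gradient $p_i$ there. For $\zeta_i+(h,\xi)\in\Gamma_i$ and $|k|\le\delta'$ we thus have
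$$f_i(\zeta_i+(h,\xi))-(h_i+h)^2-4|\xi_i+\xi-y_i-k|^2\le\hat f_i(y_i+k)\le\hat f_i(y_i)+p_i\cdot k+\tfrac12A_ik\cdot k.$$
Expanding the squares,
\begin{equation}\label{magic}
f_i(\zeta_i+(h,\xi))\le f_i(\zeta_i)+a_ih+h^2+p_i\cdot\xi+\tfrac12\big(A_ik\cdot k+8|\xi-k|^2\big).
\end{equation}
Put $\Lambda=16\Lambda_d\ge\max(8,2\|A_i\|)$ and $M_i=\Lambda A_i(\Lambda I+A_i)^{-1}$. Then $\|M_i\|\le2\|A_i\|$ and
$$M_i\xi\cdot\xi=\min_{k\in\R^d}\big(A_ik\cdot k+\Lambda|\xi-k|^2\big).$$
The minimizer $k=\Lambda(\Lambda I+A_i)^{-1}\xi$ satisfies $|k|\le2|\xi|$. Using it in \eqref{magic} proves item 2 with radius $\delta'/2$. Choosing $k=\xi$ in both minima gives
$$M_1\xi\cdot\xi+M_2\xi'\cdot\xi'\le(A_1+A_2)\xi\cdot\xi+\Lambda|\xi-\xi'|^2,$$
which proves item 3. $\diamond$

\subsection{Comparison}
With Proposition \ref{sums} available, the usual doubling of variables can be carried out at scale $\delta$.

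\begin{Lemma}\label{comp}
There is $\mu\ge1$, depending only on $d$ and $C_0$, and there are $c,C$, such that for $\eps\in(0,1]$ and $0<\delta\le c\,r(\eps)^\nu$ we have
$$v^+_\delta-v^-_\delta\le C\eps(1+|x|^2)\quad\text{on }S.$$
\end{Lemma}

\noindent Proof: put $\theta=c_0\,r(\eps)$ with $c_0\in(0,1)$. The constants are chosen in this order: $\mu$ large, then $c_0$ small, then $c$ small. Below, $C$ may depend on $\mu$ but not on $c_0$ or $c$. By \eqref{sizes},
\begin{equation}\label{theta}
K^2\theta\le c_0,\qquad K\theta\le c_0\eps,\qquad\omega_R(\theta)\le1/K.
\end{equation}
The choice of $c$ makes $\delta/\theta^\nu$ as small as we need.

\medskip
\noindent{\bf 1. (Near the terminal time)}
Fix a smooth function $\chi$ on $\R^d$, constant outside $B_2$, with $\chi(0)=0$ and $\chi(\xi)\ge|\xi|^2\wedge1$. For $|y|\le R-1$ let
$$\varphi(t,x)=g(y)+\eps+K\chi(x-y)+C'K(1+|y|^2)(T-t).$$
By \eqref{K0} and $K\ge K_0\ge2$, we have $\varphi(T,\cdot)\ge g$. We claim that $\varphi\in\mathcal U^+_\delta$ for $C'$ large, depending on $d$ and $C_0$. If $|x-y|>3$, then on $B_1(t,x)$ the function $\varphi$ is a decreasing affine function of time, and serves as its own polynomial. If $|x-y|\le3$, let $P(t',x')$ be the first order Taylor polynomial of $\varphi$ at $(t,x)$ plus $\frac K2\sup\|D^2\chi\|\,|x'-x|^2$. Then $P\ge\varphi$, and {\bf (LG)} gives $\A^{u,v}P(t,x)\le0$ for $C'$ large. In both cases the gradient and the Hessian are bounded by $CK^2\le1/\delta$. This proves the claim, so $v^+_\delta(t,y)\le\varphi(t,y)$.

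A symmetric barrier bounds $v^-_\delta$. By \eqref{theta}, for small $c_0$,
\begin{equation}\label{terminal}
\max\big\{v^+_\delta(t,y)-g(y),\ g(y)-v^-_\delta(t,y)\big\}\le\eps+\tfrac\eps4(1+|y|^2)\quad\text{if }t\ge T-2\theta,\ |y|\le R-1.
\end{equation}

\medskip
\noindent{\bf 2. (Doubling of variables)}
Let
$$\phi(t,x,s,y)=Ke^{-\lambda t}|x-y|^2+8\theta^{-2}(t-s)^2+\eps e^{\mu(T-t)}(1+|x|^2).$$
It is enough to show that $v^+_\delta(t,x)-v^-_\delta(s,y)-\phi\le3\eps$ on $S\times S$. Assume the contrary. The left-hand side attains its maximum at some $\bar z_1=(\bar t,\bar x)$, $\bar z_2=(\bar s,\bar y)$. Write
$$\bar K=Ke^{-\lambda\bar t}\in[K_0,K],\qquad\bar\eps=\eps e^{\mu(T-\bar t)}\ge\eps.$$
At the maximum $\phi\le2$. Hence
$$|\bar x|\le\sqrt{2/\eps}\le R-2,\qquad|\bar x-\bar y|\le1,\qquad|\bar t-\bar s|\le\theta/2.$$
Suppose $\bar t\vee\bar s\ge T-\theta$. Then \eqref{terminal} applies at both points. Since $1+|\bar y|^2\le3(1+|\bar x|^2)$, the maximum is at most $g(\bar x)-g(\bar y)+2\eps-K_0|\bar x-\bar y|^2\le3\eps$, which was excluded. So $\bar t,\bar s<T-\theta$.

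\medskip
\noindent{\bf 3. (Test polynomials)}
From now on, $\phi_t,\phi_x,\phi_s,\phi_y$ are evaluated at $(\bar z_1,\bar z_2)$. By \eqref{sizes} and \eqref{theta}, on the set $|x|,|y|\le R$ the second derivatives of $\phi$ in the time variables are bounded by $C\theta^{-2}$, and the mixed time-space derivatives by $C\theta^{-1}$. In the space variables $\phi$ is quadratic.

Let $\Gamma_i=\{\zeta\in B_1:\bar z_i+\zeta\in S\}$, and take $\zeta=(h,\xi)\in\Gamma_1$, $\zeta'=(h',\xi')\in\Gamma_2$. For small $c_0$, Young's inequality gives
$$C\theta^{-1}|(h,h')||(\xi,\xi')|+C\theta^{-2}|(h,h')|^2\le\eps|(\xi,\xi')|^2+\theta^{-3}|(h,h')|^2.$$
By Taylor's formula in the time variables, it follows that
$$\phi(\bar z_1+\zeta,\bar z_2+\zeta')-\phi(\bar z_1,\bar z_2)\le Q_1(\zeta)+Q_2(\zeta')+\bar K|\xi-\xi'|^2,$$
where
\begin{align*}
Q_1(h,\xi)&=\phi_th+\phi_x\cdot\xi+2\bar\eps|\xi|^2+\theta^{-3}h^2,\\
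Q_2(h,\xi)&=\phi_sh+\phi_y\cdot\xi+2\bar\eps|\xi|^2+\theta^{-3}h^2.
\end{align*}
Thus Proposition \ref{sums} applies, with $N=\bar K$ and $r=\theta^4$, to
$$f_1=v^+_\delta(\bar z_1+\cdot)-v^+_\delta(\bar z_1)-Q_1,\qquad f_2=v^-_\delta(\bar z_2)-v^-_\delta(\bar z_2+\cdot)-Q_2.$$
Put $z_i=(t_i,x_i)=\bar z_i+\zeta_i$. For small $c_0$ we have $|\zeta_i|\le C\theta^4\le\theta/4$. So $t_i<T$, $|t_1-t_2|\le\theta$ and $|x_i|\le R$. For small $c$, the radius of touching is $\theta^\nu/C\ge2\delta$, and $B_{2\delta}(\zeta_i)\subset B_1$. Therefore
$$P_1=v^+_\delta(\bar z_1)+(Q_1+\Pi_1)(\cdot-\bar z_1)$$
touches $v^+_\delta$ from above at $z_1$, and
$$P_2=v^-_\delta(\bar z_2)-(Q_2+\Pi_2)(\cdot-\bar z_2)$$
touches $v^-_\delta$ from below at $z_2$, both with radius $2\delta$. Their derivatives satisfy
\begin{equation}\label{derivs}
\begin{gathered}
|DP_1(z_1)-(\phi_t,\phi_x)|+|DP_2(z_2)+(\phi_s,\phi_y)|\le C\theta,\\
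(P_1)_{xx}=M_1+4\bar\eps I,\qquad(P_2)_{xx}=-M_2-4\bar\eps I,
\end{gathered}
\end{equation}
as well as $|DP_i(z_i)|+\|D^2P_i\|\le C\theta^{-3}\le1/(2\delta)$. By Theorem \ref{perron}, $\HH^+P_1(z_1)\ge0\ge\HH^+P_2(z_2)$. Hence there is a pair $(u,v)\in U\times V$ with
\begin{equation}\label{visc}
0\le\A^{u,v}P_1(z_1)-\A^{u,v}P_2(z_2).
\end{equation}

\medskip
\noindent{\bf 4. (The contradiction)}
Let $b_i,\sigma_i$ be the coefficients at $(z_i,u,v)$, and let
$$J=(1+L(R)^2)\bar K|\bar x-\bar y|^2+\bar\eps(1+|\bar x|^2)>0.$$
We write $C_*$ for constants that depend only on $d$ and $C_0$, and not on $\mu$. We have $|b_i|+|\sigma_i|\le C_*(1+|\bar x|)$. For small $c_0$, by \eqref{sizes} and \eqref{theta},
\begin{align*}
|b_1-b_2|+|\sigma_1-\sigma_2|&\le L(R)\big(|\bar x-\bar y|+C\theta^4\big)+(1+|x_1|)\,\omega_R(\theta)\\
&\le L(R)|\bar x-\bar y|+(3+|\bar x|)/K.
\end{align*}
Consequently $\bar K(|b_1-b_2|^2+|\sigma_1-\sigma_2|^2)\le C_*J$.

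We insert \eqref{derivs} into \eqref{visc}. The errors of size $C\theta$ contribute at most $C\theta(1+|\bar x|)\le J$ for small $c_0$. The time derivatives contribute $\phi_t+\phi_s=-\mu J$. The first order terms contribute
$$b_1\cdot\phi_x+b_2\cdot\phi_y=2\bar K(\bar x-\bar y)\cdot(b_1-b_2)+2\bar\eps\,\bar x\cdot b_1\le C_*J.$$
For the second order terms, apply item 3 of Proposition \ref{sums} to corresponding columns of $\sigma_1$ and $\sigma_2$. Since $\bar K\theta\le\eps$, they contribute at most
$$C_*\bar K\big(|\sigma_1-\sigma_2|^2+\theta|\sigma_1|^2\big)+2\bar\eps\big(|\sigma_1|^2+|\sigma_2|^2\big)\le C_*J.$$
Altogether $0\le(C_*-\mu)J$. This is a contradiction for $\mu=C_*+1$. $\diamond$

\subsection{Monotone Schemes}
The envelopes $v^\pm_\delta$ also bound numerical solutions. Let $\mathcal G\subset S$ be closed, for example a space-time lattice. Following \cite{bs}, a \emph{monotone scheme} is a real function $\mathcal S(z,a,\varphi)$, defined for $z\in\mathcal G$ with $t<T$, $a\in\R$ and $\varphi\in C_b(\mathcal G)$, which is non-increasing in $\varphi$.

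\begin{Corollary}\label{schemes}
Assume the standing assumptions and {\bf (H)}. Let $\mathcal S$ be a monotone scheme such that, for some integer $k\ge2$ and some $\eta>0$,
$$|\mathcal S(z,\varphi(z),\varphi)+\HH^+\varphi(z)|\le\eta\,(1+|x|)^k\,\|\varphi\|_{C^k}$$
for all $\varphi\in C^\infty_b(\R^{1+d})$ and all $z\in\mathcal G$ with $t<T$. Let $w\in C_b(\mathcal G)$ satisfy $\mathcal S(z,w(z),w)=0$ for $t<T$ and $w=g$ for $t=T$. Then
$$|w-V^+|\le C(1+|x|^2)\,\eta^{\frac1{k(2\nu+1)}}\quad\text{on }\mathcal G,$$
where $C$ also depends on $k$ and $\|w\|_\infty$. The same holds for the lower equation.
\end{Corollary}

\noindent Proof: let $\eps\in(0,1]$ and $\delta=c\,\eps^{2\nu}$, so that item 1 of Theorem \ref{main} applies. Take $\psi$ from \eqref{psi}. Suppose that $M=\sup_{\mathcal G}(w-v^+_\delta-\eps\psi)$ is positive. It is attained at some $z=(t,x)$ with $t<T$ and $\eps\psi(z)\le C$. Let $P$ be the polynomial of $v^+_\delta$ at $z$. Choose a smooth cut-off $0\le\chi\le1$, supported in $B_\delta(z)$ and equal to $1$ near $z$, whose derivatives of order $j\le k$ are bounded by $C\delta^{-j}$. Then
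$$\varphi=\chi\,(P+\eps\psi+M)+(1-\chi)\|w\|_\infty$$
satisfies $\varphi\ge w$ on $\mathcal G$, $\varphi(z)=w(z)$, $\|\varphi\|_{C^k}\le C\delta^{-k}$ and $\HH^+\varphi(z)\le-\eps$. Monotonicity and consistency give
$$0\ge\mathcal S(z,\varphi(z),\varphi)\ge\eps-C\eta\,\eps^{-k/2-2k\nu}.$$
Since $1+k/2\le k$, this is false if $\eps^{k(2\nu+1)}=2C\eta$. For that $\eps$ we get $w\le v^+_\delta+\eps\psi\le V^++C\eps(1+|x|^2)$. If that $\eps$ exceeds $1$, the estimate is trivial. The lower bound is obtained in the same way from $v^-_\delta-\eps\psi$. $\diamond$

\section{Conclusions}
Under the assumptions of \cite{s1}, the values over elementary strategies are approached by sampled feed-backs, at a speed determined by the moduli of the data. Under {\bf (H)} the speed is algebraic, for degenerate equations and without convexity, and the same is true for monotone schemes. The envelopes $v^\pm_\delta$ play the role that mollified semi-solutions play in the convex theory: they are not smooth, but each has the one-sided expansion that It\^o's Lemma or a consistency estimate requires.

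The exponent $\gamma$ is of order $d^{-2}$, because Lemma \ref{core} uses a measure estimate once for each coordinate. It is much smaller than the exponent $1/4$ known for one player \cite{jpr}. We do not know the best exponent for games, nor whether it can be chosen independent of the dimension.

\end{document}
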